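\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem*{theorema}{Main Theorem}
\newtheorem*{theoremb}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Asymptotic likelihood of strange attractors]{Asymptotic likelihood of strange attractors for the dissipative standard family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dissipative standard family of diffeomorphisms of the cylinder. Its Jacobian is a constant $b$, and for $b=0$ it reduces to the circle maps $x\mapsto x+a+L\Phi(x)$. Fix $\gamma>1$. For large $L$ and every $0<b\le L^{-\gamma}$ we construct a set of values of $a$, of measure tending to one as $L\to\infty$, for which the map has a unique SRB measure, Lebesgue almost every point is generic for it, and all invariant measures are hyperbolic of saddle type. Earlier constructions require $b$ to be extremely small, and give only a set of positive measure and SRB measures of dimension close to one. The dimensions obtained here approach any prescribed number between $1$ and $3/2$.
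\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Is a dissipative system that stretches and folds strongly chaotic for most values of its parameters? Here ``most'' refers to Lebesgue measure. ``Chaotic'' means that almost every orbit is distributed according to an \emph{SRB measure}: an invariant probability measure with a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds.

Let $\Phi\colon S^1=\mathbb R/\mathbb Z\to\mathbb R$ be a $C^\infty$ Morse function. For the circle maps $x\mapsto x+a+L\Phi(x)$ the answer is affirmative. Building on \cite{J,BC1,Ts}, Takahasi \cite{T} proved that derivatives grow exponentially along all critical orbits for a set of $a\in[0,1)$ whose measure tends to one as $L\to\infty$. These maps are the limit $b=0$ of the \emph{dissipative standard family}
$$F_{a,b,L}(x,y)=\bigl(x+a+by+L\Phi(x),\ by+L\Phi(x)\bigr)$$
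on $S^1\times\mathbb R$, which goes back to Zaslavsky \cite{Z}. This family is the basic model of a periodically kicked limit cycle. After rescaling $v$, it is the time-$T$ map of
$$\dot x=\Omega+\varsigma v,\qquad \dot v=-\varrho v+A\Phi(x)\sum\nolimits_n\delta(t-nT),$$
with $a=\Omega T$, $b=e^{-\varrho T}$ and $L=\varsigma A(1-b)/\varrho$.

Much less is known for $b>0$. The theory of strange attractors with tangencies was created by Benedicks and Carleson \cite{BC2} and developed in \cite{MV,BY,BV,WY1,Be}. Wang and Young \cite{WY2} applied it to kicked limit cycles and obtained SRB measures for parameter sets of positive measure. This theory is perturbative in two ways. The good parameters are found near special ones, and no lower bound for their measure uniform in $L$ results. Moreover, $b$ is chosen after the one-dimensional family and is extremely small, so the SRB measures have dimension close to one. Going beyond this strong contraction is posed as a problem in \cite{LY}. Without it, positive exponents are known after adding noise \cite{BXY}. They are also known for the conservative standard map, by the recent preprints \cite{O,S}, whose arguments use the invariance of area.

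In this paper we remove the first restriction, and replace the second by the condition $b\le L^{-\gamma}$ with any $\gamma>1$. The attractor has height of order $L$, so the term $by$ has size $bL$ on it. Up to an arbitrarily small loss in the exponent, we therefore cover the whole range in which the first coordinate of the map is uniformly close to the circle map.

\subsection{Statement of the result}
A point is \emph{generic} for a measure $\nu$ if its empirical measures converge to $\nu$. These points form the \emph{basin} of $\nu$.

\begin{theorema}
For every $\gamma>1$ there exist $c,\lambda>0$ with the following property. For all large $L$ and all $0<b\le L^{-\gamma}$ there is a set $A_{b,L}\subset[0,1)$ of Lebesgue measure at least $1-L^{-c}$ such that, for every $a\in A_{b,L}$:
\begin{itemize}
\item[(a)] $F_{a,b,L}$ has a unique SRB measure $\nu$. It is Bernoulli, and Lebesgue almost every point of the cylinder is generic for it.
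\item[(b)] The positive Lyapunov exponent of $\nu$ is $\log L+O(\log\log L)$.
\item[(c)] Every ergodic invariant probability measure has a Lyapunov exponent at least $\lambda\log L$. In particular, all periodic points are saddles.
\end{itemize}
The constants, and the lower bound on $L$, depend only on $\Phi$ and $\gamma$.
\end{theorema}

If $\chi$ is the exponent in (b), Young's formula \cite{Y} gives $\dim\nu=1+\chi/(\chi+|\log b|)$. Hence, for $b=L^{-\gamma}$,
$$\dim\nu\longrightarrow 1+\frac1{1+\gamma}\qquad\text{as }L\to\infty,$$
and the limit can be any number in $(1,3/2)$. Some parameters must be excluded, because there is an attracting fixed point for a nonempty open set of $a$. The range $b\ge 1/L$, which contains the case of fixed $b$, is not reached by our method.

\subsection{Outline of a proof}
Write $\chi(z)=\limsup_n\frac1n\log\|DF^n(z)\|$. We use the following result of Burguet \cite[Theorem 1]{Bu}; see also \cite{BCS}.

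\begin{theoremb}
A $C^\infty$ diffeomorphism $F$ of a compact surface has a countable family of ergodic SRB measures such that Lebesgue almost every $z$ with $\chi(z)>0$ is generic for one of them, whose positive exponent equals $\chi(z)$.
\end{theoremb}

The main task is thus to estimate derivatives. An orbit solves a second order recurrence, and its derivatives are tridiagonal determinants. To each time we attach an effective multiplier, which takes into account both the past and the future. Its \emph{depth} measures how small it is. We formulate one condition on sequences of depths, \emph{regularity}, under which a determinant is comparable to the product of the multipliers.

We do not construct critical points, and there is no induction on parameter sets. A first violation of regularity produces a finite pattern with a certain resolution $\rho$. We label the orbits that realize the pattern, and show that equal labels force the parameters to agree up to about $\rho$. Roughly $\rho^{-1/2}$ labels are needed for the future and $\rho^{-1/(1+\gamma)}$ for the past. The sum of these exponents is less than one exactly when $\gamma>1$. The argument is short because losses of size $(\log L)^n$ in $n$ steps are affordable.

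Bound periods, and exclusion over a fractal set of critical orbits, are ideas of \cite{BC1,BC2}. Our records correspond to the essential returns of \cite{Ts,T}, and as in \cite{T} we work on the whole parameter interval. Describing pieces of orbits by boundary value problems is familiar from \cite{AA,PY,Be}, and tridiagonal matrices are also used in \cite{S}. We eliminate sites in an order resembling the decimation of \cite{MDH}. The treatment of orbits with infinitely many very close returns is inspired by \cite{BV}.

Section 2 defines depth, and Section 3 recovers expansion from regularity. Section 4 compares two orbits. Section 5 excludes parameters, and Section 6 proves regularity for the remaining ones. Section 7 derives the theorem.

\section{Fundamental lemmas}

\subsection{Constants}
Write $F=F_{a,b,L}$ and $g(x)=(1+b)x+L\Phi(x)$. Put $\Lambda=C_0L$, where $C_0$ depends only on $\Phi$ and is so large that $|g'|,|g''|,L|\Phi|\le\Lambda/10$. Decreasing $\gamma$ slightly, we may assume $b\le\Lambda^{-\gamma}$. Then $\eta:=b\Lambda\to0$ as $L\to\infty$. The annulus $\A=\{|y|\le\Lambda\}$ is forward invariant, and every orbit enters it.

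Fix $\mu\in(0,1/4)$ so small that
$$\theta:=2-\frac1{1-\mu}-\frac2{1+\gamma}>0 .$$
Next we fix a small $\ep>0$ with $1/\ep\in\mathbb N$, and put $B=8b/\ep^2$. The letter $C$ denotes constants depending only on $\Phi,\gamma,\mu$. The letter $K$ denotes constants that may also depend on $\ep$. We choose $L$ last; in particular $B\Lambda$ is as small as we wish.

Since $\Phi$ is Morse, there is $c_0>0$ such that
\begin{equation}\label{morse}
|g'(x)|\le2c_0\Lambda,\ \ |x-x'|\le c_0\quad\Longrightarrow\quad\Lambda|x-x'|\le C|g'(x)-g'(x')|.
\end{equation}

Orbits $z_k=(x_k,y_k)$, $k\in\mathbb Z$, are always lifted to $\mathbb R^2$. They satisfy
\begin{equation}\label{rec}
x_{k+1}=x_k+a+by_k+L\Phi(x_k)=g(x_k)-bx_{k-1}+(1-b)a .
\end{equation}
We put $V_k=g'(x_k)$. Integer times are called \emph{sites}. The sites of an interval $(i,j)$ are the integers $i<k<j$.

\subsection{Determinants}
For any real sequence $V$ define
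$$\Delta(i,i)=0,\quad\Delta(i,i+1)=1,\quad\Delta(i,j+1)=V_j\Delta(i,j)-b\Delta(i,j-1).$$
This is the determinant of the tridiagonal matrix with diagonal $V_{i+1},\dots,V_{j-1}$ and off-diagonal entries $\sqrt b$. Hence all identities for $\Delta$ have mirror images under reversal of time. For an orbit, $\Delta(i,j)=\partial x_j/\partial x_{i+1}$ at fixed $x_i$.

If $\Delta(i,j)\ne0$, put
$$\alpha_k(i,j)=\frac{\Delta(k,j)}{\Delta(i,j)},\qquad\beta_k(i,j)=\frac{\Delta(i,k)}{\Delta(i,j)},\qquad\omega(i,j)=\frac{b^{j-i}}{|\Delta(i,j)|}.$$
We call $(i,j)$ \emph{forward tame} if $\sum_{i<k<j}|\alpha_k|\le\frac12$, and \emph{backward tame} if $\sum_{i<k<j}|\beta_k|\le\frac12$. A \emph{frame} at $t$ is a pair $i<t<j$ such that $(i,t)$ is backward tame and $(t,j)$ is forward tame. Its \emph{error} is $\omega(i,t)+\omega(t,j)$, and its \emph{value} is
$$E_t(i,j)=V_t-b\beta_{t-1}(i,t)-b\alpha_{t+1}(t,j).$$
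Expanding the determinant along row $t$ gives
\begin{equation}\label{split}
\Delta(i,j)=\Delta(i,t)\,E_t(i,j)\,\Delta(t,j).
\end{equation}
For $i\le k\le t\le j$ we also have
\begin{equation}\label{plucker}
\Delta(i,t)\Delta(k,j)-\Delta(i,j)\Delta(k,t)=b^{t-k}\Delta(i,k)\Delta(t,j),
\end{equation}
because both sides solve the recurrence in $j$ and agree for $j=t,t+1$.

Suppose that $u_{k+1}=V_ku_k-bu_{k-1}+\sigma$. Variation of constants gives
\begin{equation}\label{dir}
\begin{aligned}
\frac{u_j}{\Delta(t,j)}&=u_{t+1}-b\alpha_{t+1}(t,j)u_t+\sigma\sum_{t<k<j}\alpha_k(t,j),\\
\frac{b^{t-i}u_i}{\Delta(i,t)}&=b\bigl(u_{t-1}-\beta_{t-1}(i,t)u_t\bigr)+\sigma\sum_{i<k<t}b^{t-k}\beta_k(i,t).
\end{aligned}
\end{equation}
Adding these for a frame, we obtain the transversality relation
\begin{equation}\label{trans}
\frac{|\sigma|}4\le\frac{|u_j|}{|\Delta(t,j)|}+\omega(i,t)|u_i|+|E_t(i,j)u_t|.
\end{equation}

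\begin{lemma}\label{lip}
Let $(t,j)$ be forward tame for $V$, and let $(t,j')$ be forward tame for $V'$. Then
$$b\,|\alpha_{t+1}(t,j)-\alpha'_{t+1}(t,j')|\le\sum_{t<k<\min(j,j')}b^{k-t}|V_k-V'_k|+\omega(t,j)+\omega'(t,j').$$
The mirror statement holds for backward tame intervals.
\end{lemma}

\begin{proof}
Assume $j\le j'$ and put $W_k=\alpha_k\alpha'_{k+1}-\alpha_{k+1}\alpha'_k$. Since $\alpha_{k-1}=V_k\alpha_k-b\alpha_{k+1}$, we have $W_{k-1}=(V_k-V'_k)\alpha_k\alpha'_k+bW_k$ for $t<k<j$. Iterate this, using $W_t=\alpha'_{t+1}-\alpha_{t+1}$ and $|W_{j-1}|\le1/|\Delta(t,j)|$.
\end{proof}

\subsection{Depth}
For an orbit and a site $t$, let
$$\Omega_t=\inf\bigl\{|\text{value}|+\ep^{-1}\cdot\text{error}\bigr\},$$
where the infimum is over all frames at $t$. The frame $(t-1,t+1)$ shows that $\Omega_t\le\Lambda/4$. Call a number $m\ge0$ \emph{dyadic} if $\Lambda^m$ is a power of $2$. The \emph{depth} $d_t$ is the dyadic number with
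$$2\Omega_t<\Lambda^{1-d_t}\le4\Omega_t,$$
and $d_t=\infty$ if $\Omega_t=0$.

Let $0\le m\le d_t$ be finite, and put $e=\Lambda^{1-m}$. Then some frame at $t$ has a value $E$ with $|E|\le e/2$ and has error at most $\ep e/2$. The first such frame in a fixed enumeration is the \emph{witness at level} $m$. Its existence implies $|V_t|\le e+b$.

\section{Recovering expansion}

\subsection{Profiles and bound periods}
A \emph{profile} is a sequence of real numbers $m_k\ge0$ indexed by consecutive sites. An orbit \emph{carries} it if $m_k\le d_k$ for all $k$, and does so \emph{exactly} at $k$ if $m_k=d_k$. Put
$$e_k=\Lambda^{1-m_k},\quad\delta_k=\Lambda^{-m_k},\quad P(i,j)=\prod_{i<k<j}e_k,\quad R(i,j)=\frac{B^{j-i}}{P(i,j)}.$$
Note that $R(i,j)=R(i,t)R(t,j)/e_t$. We write $S(i,j)$, $S[i,j)$ and $S(i,j]$ for the sums of $1-m_k$ over the indicated sets of integers.

Define $h_k$, up to an additive constant, by $h_n-h_t=S[t,n)+m_n-m_t$. Then
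\begin{equation}\label{height}
h_n-h_t=2S[t,n)-S(t,n]=S(t,n]+2(m_n-m_t).
\end{equation}
A site $n\ge i$ is a \emph{record from} $i$ if $h_n\ge h_k$ for all $k\in[i,n]$. Let $t^+$ be the first record from $t$ after $t$. The sites between $t$ and $t^+$ form the bound period of $t$. Let $t^*$ be the least $n>t$ with $S(t,n]\le2\mu(n-t)$. We set $t^+$ or $t^*$ equal to $\infty$ if it does not exist in the domain of the profile. Directly from the definition,
\begin{equation}\label{nest}
t<k<t^*<\infty\quad\Longrightarrow\quad k^*\le t^*.
\end{equation}

A site $t$ is \emph{good} if $t^*=\infty$ or $S[t,t^*)\ge\mu(t^*-t)$. In words, the growth after $t$ does not break down until the loss at $t$ has been repaid. A profile is \emph{regular} if all its sites are good. Regularity is preserved by restriction to a subinterval, and by lowering the first or the last value.

An interval $(i,j)$ is
\begin{itemize}
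\item \emph{forward good} if $P(i,t)e_t\ge\Lambda^{\mu(t-i)}$ for all its sites $t$;
\item \emph{backward good} if $e_tP(t,j)\ge\Lambda^{\mu(j-t)}$ for all its sites $t$;
\item \emph{left closed} if $R(i,t)\le e_t$ for all its sites $t$, \emph{right closed} if $R(t,j)\le e_t$ for all its sites $t$, and \emph{closed} if both hold.
\end{itemize}
Since $P(i,j)\le\Lambda^{j-i-1}$, for any $e=\Lambda\delta>0$ we have
\begin{equation}\label{basic}
P(i,j)e\ge1\quad\Longrightarrow\quad\delta\ge\Lambda^{-(j-i)}\ \text{ and }\ R(i,j)\le B^{j-i}e\le B\Lambda\,e\delta .
\end{equation}
In particular, forward good intervals are left closed, and backward good intervals are right closed.

Given $i$, put $q_{i+1}=0$. For $t>i+1$, let $k$ be the last record from $i+1$ before $t$, and put
$$q_t=\max\{0,\ S[k,t)-m_k\}=\max\{0,\ \log_\Lambda(P(k,t)e_k\delta_k)\}.$$
This vanishes unless $t=k^+$. Put $Q(i,n)=\sum_{i<t\le n}q_t$.

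\begin{lemma}\label{comb}
For a regular profile the following hold.
\begin{itemize}
\item[(a)] If $t^*<\infty$, it is a record from $t$. Hence $t^+\le t^*$, and $(t,n)$ is forward good for $t<n\le t^+$.
\item[(b)] If $n$ is a record from $i+1$, then $(i,n)$ is backward good and
$$S(i,n)\ge\mu(n-i-1)+(1-\mu)Q(i,n).$$
\item[(c)] Let $m\ge0$, and suppose $m_k\le m$ at all sites of $(i,j)$. If $m_j\ge m$, then $j$ is a record from $i+1$. If $m_i\ge m$, then $(i,j)$ is forward good. If both hold, then $P(i,j)\Lambda^{1-m}\ge\Lambda^{\mu(j-i)}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{height}, $h_{k^*}\ge h_k$ for a good site $k$. By \eqref{nest}, for every $k\in[t,t^*)$ the sequence $k,k^*,k^{**},\dots$ reaches $t^*$.

(b) Let $n=t^+$, $\ell=n-t$ and $q=\max\{0,S[t,n)-m_t\}$. It suffices to prove
$$S[t,n)\ge\mu\ell+(1-\mu)q$$
and to sum over consecutive records. Suppose $q=0$. If $n=t^*$, the inequality says that $t$ is good. If $n<t^*$, it follows from \eqref{height}. Suppose $q>0$. From $h_{n-1}\le h_t$ we get $q\le1$. Since $n-1<t^*$,
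$$2S[t,n)=q+1+S(t,n)\ge q+1+2\mu(\ell-1)\ge2\mu\ell+2(1-\mu)q .$$

(c) Suppose $m_j\ge m$ and $j$ is not a record. Let $k$ be the last record before $j$. Then $j<k^*$, so $S(k,j]>0$. This contradicts \eqref{height}, because $h_j<h_k$ and $m_j\ge m_k$.

Suppose $m_i\ge m$. For a site $n$, let $k$ be the last record from $i$ in $[i,n]$. By (a) and (b),
$$S(i,n]=S[i,k)+(m_i-m_k)+S(k,n]\ge\mu(n-i).$$
For the last assertion, lower $m_i$ to $m$. Then $j$ is a record from $i$, and (b) applies.
\end{proof}

An infinite regular profile has infinitely many records. Indeed, $t^+=\infty$ implies $t^*=\infty$, and then $h_n\to\infty$ by \eqref{height}, which is absurd. We also note that
\begin{equation}\label{count}
\text{at most $(C\log\Lambda)^\ell$ dyadic sequences of length $\ell$ have sum at most $\ell$.}
\end{equation}

\subsection{Expansion on closed intervals}
Let an orbit carry a profile exactly at $t$. A sequence $\tilde V$ \emph{matches} the orbit at $t$ if
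$$\sum\nolimits_kb^{|k-t|}|\tilde V_k-V_k|\le e_t/100 .$$
Here $k$ runs over the sites of the witness at level $m_t$, including $t$. Of course $V$ itself matches.

\begin{lemma}\label{struct}
Let an orbit carry a regular profile exactly at all sites of a closed interval $(i,j)$, and let $\tilde V$ match at these sites. Then
$$8^{-(j-i)}P(i,j)\le|\tilde\Delta(i,j)|\le P(i,j),\qquad\text{and so}\qquad\tilde\omega(i,j)\le\ep^2R(i,j).$$
If $(i,j)$ is forward good, it is forward tame for $\tilde V$. If it is backward good, it is backward tame for $\tilde V$.
\end{lemma}

\begin{proof}
We use induction on $j-i$, the case $j-i=1$ being trivial. We prove the lower bound with $8^{-(j-i-1)}$. In the forward good case we prove
$$\sum_{i<k<j}|\tilde\alpha_k(i,j)|\le2\sum_{1\le\ell<j-i}(8\Lambda^{-\mu})^\ell ,$$
and the backward good case is its mirror image.

Let $t$ be a site with maximal $m_t$. By Lemma \ref{comb}, $(i,t)$ is backward good and $(t,j)$ is forward good. Hence both are closed. By induction they form a frame, for $V$ and for $\tilde V$, with error at most $2\ep^2e_t$. The definition of depth gives $|E_t(i,j)|\ge(\frac14-2\ep)e_t$. If $E$ is the value of the witness, Lemma \ref{lip} gives
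$$|E_t(i,j)-E|\le\ep e_t,\qquad|\tilde E_t(i,j)-E|\le(\tfrac1{100}+\ep)e_t .$$
Thus $e_t/8\le|\tilde E_t(i,j)|\le e_t$, and the bounds on $\tilde\Delta$ follow from \eqref{split}.

Put $D=\tilde\Delta(i,t)\tilde E_t(i,j)$. By \eqref{split} and \eqref{plucker},
$$\tilde\alpha_k(i,j)=\begin{cases}\tilde\alpha_k(i,t)+b^{t-k}\tilde\beta_k(i,t)/D&\text{if }k<t,\\ \tilde\alpha_k(t,j)/D&\text{if }k\ge t.\end{cases}$$
So the sum for $(i,j)$ exceeds the sum for $(i,t)$ by at most $2/|D|$. If $(i,j)$ is forward good, then so is $(i,t)$, and $|D|\ge(\Lambda^\mu/8)^{t-i}$.
\end{proof}

\section{Comparing two orbits}

Consider orbits $(x_k)$ and $(x'_k)$ with parameters $a,a'\in[0,1)$. Put
$$u_k=x'_k-x_k,\qquad\sigma=(1-b)(a'-a),\qquad\bar V_k=\int_0^1g'(x_k+\tau u_k)\,d\tau .$$
Then $u_{k+1}=\bar V_ku_k-bu_{k-1}+\sigma$. Both $|\bar V_k-V_k|$ and $|V'_k-V_k|$ are at most $\Lambda\min(1,|u_k|)$. A bar marks quantities computed from $\bar V$, and matching always refers to the first orbit.

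Suppose that $z_t,z'_t\in\A$, that $d_t,d'_t\ge m_t$, and that $x_t,x'_t$ are $\ep$-close modulo $1$. Then
\begin{equation}\label{jump}
|u_{t+1}-u_t|\le C(1+\Lambda\delta_t^2).
\end{equation}
This follows from the first formula in \eqref{rec}. It is trivial unless $\delta_t$ is small. In that case $x_t$ and $x'_t$ lie within $C(\delta_t+1/\Lambda)$ of the same critical point of $\Phi$.

\subsection{Pinning}
An interval is \emph{adjacent} to $t$ if it is of the form $(t,j)$ and forward tame for $\bar V$, or of the form $(i,t)$ and backward tame for $\bar V$. Its \emph{load} at $t$ is, respectively,
$$\xi^+(t,j)=|u_j|/|\bar\Delta(t,j)|\qquad\text{or}\qquad\xi^-(i,t)=\bar\omega(i,t)|u_i| .$$
The next lemma says that a small load on one side of a site controls both sides. It does not assume that the orbits are close at any other site.

\begin{lemma}\label{pin}
Let $0\le m\le\min(d_t,d'_t)$, $e=\Lambda^{1-m}$ and $\delta=\Lambda^{-m}$. Let $E,E'$ be the values of the two witnesses at level $m$. Suppose that $|u_t|\le\ep$ and $|\sigma|\le e\delta$. Suppose also that some interval $I$ adjacent to $t$ has $\bar\omega(I)\le e$ and load at most $e\delta$. Then:
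\begin{itemize}
\item[(a)] $\Lambda|u_t|\le C(|E-E'|+\ep e)$, and in particular $|u_t|\le C\delta$;
\item[(b)] every interval $J$ adjacent to $t$ has load at most $C\delta(e+\bar\omega(J))$;
\item[(c)] $\sum_kb^{|k-t|}|\bar V_k-V_k|\le C(|E-E'|+\ep e)$, where $k$ runs over the sites of the witness of the first orbit.
\end{itemize}
\end{lemma}

Under these hypotheses we say that $t$ is \emph{pinned} at level $m$. If moreover $m=d_t$ and $|E-E'|\le\ep e$, then $\bar V$ matches at $t$ by (c).

\begin{proof}
Take $t=0$. Let $(i,j)$ be the witness of the first orbit, and write $\beta_k=\beta_k(i,0)$ and $\alpha_k=\alpha_k(0,j)$. Put
$$w^+=u_1-b\alpha_1u_0,\qquad w^-=b(u_{-1}-\beta_{-1}u_0),$$
$$\E=\sum_{i<k<j,\ k\ne0}b^{|k|}\Lambda\min(1,|u_k|).$$
By Lemma \ref{lip}, $|V_0-V'_0|\le|E-E'|+\E+\ep e$. If $e\le c_0\Lambda$, then \eqref{morse} applies. Otherwise $\Lambda|u_0|\le\ep e/c_0$. In both cases
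\begin{equation}\label{p1}
\Lambda|u_0|\le C(|E-E'|+\ep e+\E)\le C(e+\E).
\end{equation}
For an adjacent interval $J$, formulas \eqref{dir} and Lemma \ref{lip} give
\begin{equation}\label{p2}
\bigl|\xi^\pm(J)-|w^\pm|\bigr|\le(\E+\ep e+\bar\omega(J))|u_0|+|\sigma|,
\end{equation}
where the sign is that of the side on which $J$ lies. Also $w^++w^-=(E+\bar V_0-V_0)u_0+\sigma$. Taking $J=I$ we obtain
\begin{equation}\label{p3}
W:=|w^+|+|w^-|+|\sigma|+\Lambda u_0^2\le C(e+\E)^2/\Lambda .
\end{equation}

We now bound $\E$ in terms of $W$. The recurrence gives $|u_k|\le\Lambda^{k-1}(|u_0|+W)$ for $k\ge1$. For $i\le k\le0$ put $v_k=u_k-\beta_ku_0$. Then $v_0=0$ and $bv_{-1}=w^-$. For $i<k<0$,
$$bv_{k-1}=\bar V_kv_k-v_{k+1}+(\bar V_k-V_k)\beta_ku_0+\sigma .$$
Since $|\bar V_k-V_k|\le\Lambda(|v_k|+|u_0|)$ and $|u_0|\le\ep$, this yields
$$b|v_{k-1}|\le\tfrac15\Lambda|v_k|+|v_{k+1}|+W .$$
By induction, $|u_{-k}|\le|u_0|+\Lambda^{k-1}b^{-k}W$ for $1\le k\le|i|$. Using $\min(1,p+q)\le p+\sqrt q$ and $|u_0|\le\sqrt{W/\Lambda}$, we get
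$$\E\le2\sum_{k\ge1}\Bigl(\eta^k|u_0|+\eta^{k/2}\sqrt{\Lambda W}\Bigr)\le C\sqrt{\eta\Lambda W}\le C\sqrt\eta\,(e+\E).$$
Hence $\E\le\ep e$. Now (a) and (c) follow from \eqref{p1}, and (b) follows from \eqref{p2} and \eqref{p3}.
\end{proof}

\subsection{Labels for the future}
We use the following observation repeatedly. If $|u_t|\le M$, and $\lfloor x_t/p\rfloor$ and $\lfloor x'_t/p\rfloor$ are congruent modulo an integer larger than $M/p+1$, then $|u_t|\le p$.

Let a regular profile be given on the sites of a left closed interval $(0,n)$. Consider an orbit that carries it exactly, and let $E_t$ be the value of its witness at $t$. Its \emph{future label} consists of
\begin{itemize}
\item $\lfloor x_t/\ep\rfloor$ modulo $\lceil K\Lambda^{q_t}\rceil$, for $0<t\le n$, where $K$ is large;
\item $\lfloor E_t/(\ep e_t)\rfloor$, for $0<t<n$.
\end{itemize}
There are at most $K^n\Lambda^{Q(0,n)}$ future labels. The label for $(0,n)$ determines the label for every $(0,t)$ with $t<n$.

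\begin{lemma}\label{future}
Let two such orbits have the same future label. Suppose that $|u_0|\le\ep$ and $|u_1|\le C$, and that
$$|\sigma|\le e_t\delta_t,\qquad R(0,t)|u_0|\le e_t\delta_t\qquad(0<t<n).$$
Then $\bar V$ matches at all sites of $(0,n)$, and $|u_t|\le\ep$ for $0<t\le n$.
\end{lemma}

\begin{proof}
Let $0<t\le n$. Assume that every site $k$ of $(0,t)$ is pinned at level $m_k$ and matched. We first show that $|u_t|\le C\Lambda^{q_t}$, so that $|u_t|\le\ep$ by the labels. For $t=1$ this is a hypothesis.

For $t>1$, let $k$ be the last record from $1$ before $t$. Then $(k,t)$ is forward good. If it is right closed, Lemmas \ref{struct} and \ref{pin}(b) give
$$|u_t|\le C\delta_k\bigl(e_kP(k,t)+b^{t-k}\bigr)\le C\Lambda^{q_t}.$$
Otherwise let $k'$ be its last site with $R(k',t)>e_{k'}$. Then $(k',t)$ is right closed. None of its sites $k''$ has $m_{k''}\ge m_{k'}$. Indeed, for the first such site, Lemma \ref{comb}(c) and \eqref{basic} would give
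$$R(k',t)=R(k',k'')R(k'',t)/e_{k''}\le e_{k'}.$$
So $(k',t)$ is forward good, and the same estimate applies at $k'$. As $e_{k'}P(k',t)<1$, it gives $|u_t|\le C$.

It remains to pin $t$ when $t<n$. Let $i$ be the last site of $(0,t)$ with $m_i\ge m_t$, or $i=0$ if there is none. By Lemma \ref{comb}, $(i,t)$ is backward good and closed, so it is adjacent to $t$. We have $R(i,t)\le e_t$ and $R(i,t)|u_i|\le e_t\delta_t$. For $i=0$ these are hypotheses, and for $i>0$ they follow from Lemma \ref{comb}(c) and \eqref{basic}. So $t$ is pinned at level $m_t$, and it is matched by the labels.
\end{proof}

\subsection{Labels for the past}

\begin{lemma}\label{past}
Let a regular profile on $[s,0]$ satisfy $m_k\le m_0$ for all $k$. Put $\rho=e_0\delta_0$ and $R_t=R(t,0)$. Suppose that $s$ is the largest $t<0$ with $R_t\delta_t\le\rho$. Consider the orbits with $z_s\in\A$ that carry the profile, exactly at the sites of $(s,0)$.

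These orbits can be given \emph{past labels}, with at most $K^{|s|}(\Lambda/\rho)^{1/(1+\gamma)}$ values, so that the following holds. If two of them have the same past label, $\ep^2|\sigma|\ge\rho$ and $|u_0|\le\sqrt{|\sigma|/\Lambda}$, then some interval $(t,0)$ adjacent to $0$ satisfies
$$\xi^-(t,0)\le C\ep|\sigma|,\qquad\bar\omega(t,0)\le\sqrt{|\sigma|}.$$
\end{lemma}

\begin{proof}
\emph{Step 1: the labels.} For $s\le t<0$ put
$$r_t=\frac{b^{|t|}}{P(t,0)},\qquad\kappa_t=\min_{t<k<0}\frac{r_k\delta_k}{r_t},\qquad n_t=\max\{1,\min(\kappa_t,\Lambda\delta_t^2)\},$$
with $\kappa_{-1}=\infty$. Put $p_t=\ep$ for $t>s$, and $p_s=\max(\ep,\rho/R_s)$. For each $t$, the label records
\begin{itemize}
\item $\lfloor x_t/\ep\rfloor$ modulo $1/\ep$;
\item $\lfloor x_t/p_t\rfloor$ modulo $\lceil Cn_t/p_t\rceil+2$, where $C$ is large;
\item $\lfloor E_t/(\ep e_t)\rfloor$, if $t>s$.
\end{itemize}
Since $R_t>\rho$ for $t>s$, there are at most $K^{|s|}\prod_t\bar n_t$ labels, where
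$$\bar n_t=\max\{1,\ n_t\min(1,R_t/\rho)\}\le n_t\le\Lambda .$$

Put $X_t=r_t\min(\kappa_t,\Lambda)$. Then $X_{-1}=b\Lambda$ and $X_{t-1}\le X_t$. If $n_t>1$, then $r_t\le X_t/n_t$ and $\delta_t\ge\sqrt{n_t/\Lambda}$. Using $b\le\Lambda^{-\gamma}$ and $n_t\le\Lambda$, we obtain
$$X_{t-1}\le\Lambda r_{t-1}=\frac{br_t}{\delta_t}\le\frac{X_t}{n_t}\,b\sqrt{\frac\Lambda{n_t}}\le X_t\,n_t^{-1-\gamma}.$$
Let $t$ be the smallest site with $\bar n_t>1$; if there is none, the count is trivial. Then $\bar n_t\le n_tR_t/\rho\le K^{|s|}X_t/\rho$. Therefore
$$\Bigl(\prod_k\bar n_k\Bigr)^{1+\gamma}\le\frac{b\Lambda}{X_t}\cdot\Lambda^\gamma\cdot\frac{K^{|s|}X_t}\rho\le K^{|s|}\frac\Lambda\rho .$$

\emph{Step 2: closeness.} Let $s\le t<0$. Assume that every site $k$ of $(t,0)$ is pinned at level $m_k$ and matched. We claim that $|u_t|\le Cn_t$, so that $|u_t|\le p_t$ by the labels. By \eqref{jump} it suffices to show $|u_t|\le C(1+\kappa_t)$ for $t<-1$.

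Let $k$ minimize $r_k\delta_k$ over the sites of $(t,0)$. No site $k'$ of $(t,k)$ has $m_{k'}\ge m_k$. Indeed, the last such site would satisfy $r_{k'}<r_k$, by Lemma \ref{comb}(c) and \eqref{basic}. So $(t,k)$ is backward good. If it is left closed, Lemmas \ref{struct} and \ref{pin}(b) give
$$|u_t|\le C\delta_k\bigl(1+e_k/\bar\omega(t,k)\bigr)\le C(1+\kappa_t).$$
Otherwise let $k'$ be its first site with $R(t,k')>e_{k'}$, and put $\ell=k'-t$. The mirror image of the argument in Lemma \ref{future} shows that $(t,k')$ is backward good and closed. We have $\bar\omega(t,k')\ge(b/B)^\ell e_{k'}$ and $\delta_{k'}\le R(t,k')\le B^\ell$. The same estimate at $k'$ gives $|u_t|\le C(1+(B^2/b)^\ell)\le C$.

\emph{Step 3: pinning.} Suppose in addition that $R_t>\ep|\sigma|$. Then $p_t=\ep$, also when $t=s$. By Lemma \ref{comb}, $e_tP(t,0)\ge1$. So \eqref{basic} gives $|\sigma|\le e_t\delta_t$, and hence $|u_0|\le\delta_t$.

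Let $j$ be the first site in $(t,0]$ with $m_j\ge m_t$. Then $(t,j)$ is forward and backward good, and $|u_j|\le C\delta_t$. By Lemma \ref{comb}(c),
$$\bar\omega(t,j)\le e_t,\qquad\xi^+(t,j)\le C8^{j-t}\delta_t/P(t,j)\le e_t\delta_t .$$
So $t$ is pinned at level $m_t$. If $t>s$, it is matched by the labels.

\emph{Step 4: stopping.} Apply Steps 2 and 3 to $t=-1,-2,\dots$ in turn. Suppose that we reach a first $t\ge s$ with $R_t\le\ep|\sigma|$. Then $R_t<R_k$ for all sites $k$ of $(t,0)$, which implies that $(t,0)$ is left closed. It is also backward good, hence adjacent to $0$. We have $\bar\omega(t,0)\le R_t$ and $\xi^-(t,0)\le R_tp_t\le\ep|\sigma|$, as required.

Otherwise $s$ is pinned, and we take $t=s$. Let us check that $(s,0)$ is left closed. Let $k$ minimize $R_k$ over its sites. We must show $R_s\le R_k$. If $m_s\le m_k$, this follows from $R_s\delta_s\le\rho<R_k\delta_k$. If $m_s>m_k$, the last $k'\in[s,k)$ with $m_{k'}\ge m_k$ satisfies $R_{k'}<R_k$, so $k'=s$.

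Finally, $\xi^-(s,0)\le CR_s\delta_s\le C\rho$. By \eqref{basic} we have $R_s\le\delta_s$, so $\bar\omega(s,0)\le R_s\le\sqrt\rho$.
\end{proof}

\section{Parameter exclusion}

\subsection{The rule of exclusion}
A profile on $[s,n]$, where $s<0<n$, is \emph{bad} if:
\begin{itemize}
\item[(B1)] it is regular on $[s,0]$ and on $[1,n]$, and $m_k\le m_0$ for $k<0$;
\item[(B2)] $0^*=n$, $S(0,n]=2\mu n$ and $S[0,n)=\mu n$;
\item[(B3)] $s$ is the largest $t<0$ with $R(t,0)\delta_t\le\rho$, where $\rho=e_0\delta_0$;
\item[(B4)] $m_k$ is dyadic for $k\ne s,0,n$, and $m_s$ is dyadic or equal to $m_0$.
\end{itemize}
A parameter $a$ \emph{realizes} a bad profile if some orbit with $z_s\in\A$ carries it, exactly at all sites other than $s,0,n$.

\begin{prop}\label{measure}
The parameters that realize some bad profile are covered by intervals of total length at most $L^{-c}$, where $c>0$ depends only on $\gamma$.
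\end{prop}

We define $A_{b,L}$ as the complement of these intervals in $[0,1)$.

Fix a bad profile, and put $m=m_0$ and $N=n-s$. By (B2),
\begin{equation}\label{order}
m=S(0,n)+1-\mu n,\qquad\rho=\Lambda^{1-2m}=\delta_n/P(0,n),
\end{equation}
and $P(0,t)e_t\ge\Lambda^{2\mu t}$ for $0<t\le n$. By \eqref{nest}, the sequence $1,1^*,1^{**},\dots$ reaches $n$. So $n$ is a record from $1$, and Lemma \ref{comb}(b) gives
\begin{equation}\label{Q}
m\ge(1-\mu)\bigl(1+Q(0,n)\bigr).
\end{equation}
In particular $m>1/2$. From $S(0,n)\ge2\mu(n-1)$ we get $n\le m/\mu$. Since $R(t,0)\le\Lambda^{-|t|}$ for $s\le t<0$, condition (B3) gives $|s|\le2m$. Thus $N\le(2+1/\mu)m$.

\subsection{Transversality}
Normalize the lift of a realizing orbit by $x_0\in[0,1)$. Its \emph{label} consists of $\lfloor x_0/\ep\rfloor$, its future label and its past label.

\begin{lemma}\label{two}
Two realizing orbits with the same label satisfy $|\sigma|\le\ep^{-2}8^n\rho$.
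\end{lemma}

\begin{proof}
Suppose not. We have $|u_0|\le\ep$. Since $m>1/2$, \eqref{jump} gives $|u_1|\le C$. Let $t\le n$ be the first record from $1$ with
$$8^t\delta_t/P(0,t)\le\ep^2|\sigma| .$$
It exists by \eqref{order}. Every earlier record $k$ satisfies
$$|\sigma|<\ep^{-2}(8\Lambda^{-2\mu})^ke_k\delta_k\le e_k\delta_k .$$
By Lemma \ref{comb}(c), the inequality $|\sigma|\le e_k\delta_k$ then holds at all sites of $(0,t)$. By \eqref{basic}, $R(0,k)\le e_k\delta_k$ for $0<k\le n$. So Lemma \ref{future} applies to $(0,t)$. This interval is forward and backward good. Hence it is adjacent to both $0$ and $t$, and $|u_t|\le\ep$.

Put $\delta=\ep^2|\sigma|8^{-t}P(0,t)\ge\delta_t$ and $e=\Lambda\delta$. We claim that $|u_t|\le C\delta$. This is clear if $\delta\ge1$. Otherwise $|\sigma|\le e_t\delta\le e\delta$ and $R(0,t)\le e\delta$. So $t$ is pinned at the level corresponding to $\delta$, and the claim follows. Using also $\delta_t\ge\Lambda^{-t}$, we obtain
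$$\xi^+(0,t)\le C\ep^2|\sigma|,\qquad\bar\omega(0,t)\le b^t\ep^2|\sigma|/\delta_t\le|\sigma| .$$

Put $\hat e=\sqrt{\Lambda|\sigma|}$ and $\hat\delta=\sqrt{|\sigma|/\Lambda}$, so that $\hat e\hat\delta=|\sigma|$ and $e_0\le\ep\hat e$. The last display shows that $0$ is pinned at the level corresponding to $\hat\delta$. The witnesses at level $m_0$ also satisfy the requirements for this lower level, so Lemma \ref{pin} applies with them. Their values differ by at most $e_0\le\ep\hat e$. Hence $|u_0|\le C\ep\hat\delta\le\hat\delta$.

Lemma \ref{past} now provides an interval $(t',0)$ adjacent to $0$ with $\xi^-(t',0)\le C\ep|\sigma|$ and $\bar\omega(t',0)\le\hat e$. The pair $(t',t)$ is a frame at $0$ for $\bar V$. By Lemmas \ref{lip} and \ref{pin}(c), its value is at most $C\hat e$ in modulus. So \eqref{trans} gives
$$|\sigma|/4\le C\ep^2|\sigma|+C\ep|\sigma|+C\hat e\cdot\ep\hat\delta\le C\ep|\sigma| .$$
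As $C$ does not depend on $\ep$, this is a contradiction.
\end{proof}

\subsection{Measure estimate}
\begin{proof}[Proof of Proposition \ref{measure}]
By Lemmas \ref{past} and \ref{two} and by \eqref{Q}, the parameters realizing one bad profile are covered by intervals of total length at most
$$K^N\rho\,\Lambda^{Q(0,n)}(\Lambda/\rho)^{1/(1+\gamma)}\le K^N\Lambda^{1-2m}\Lambda^{\frac m{1-\mu}-1}\Lambda^{\frac{2m}{1+\gamma}}=K^N\Lambda^{-\theta m}.$$
This is at most $(K\Lambda^{-c})^N$, where $c=\theta/(2+1/\mu)$.

The values $m_0$ and $m_n$ are determined by (B2). Moreover $S[s,0)\ge0$ and $S(0,n)\ge0$. By \eqref{count}, there are at most $(C\log\Lambda)^N$ bad profiles with given $s$ and $n$. The total length is therefore at most
$$\sum_{N\ge2}N(K\Lambda^{-c}\log\Lambda)^N\le L^{-c}.\qedhere$$
\end{proof}

\section{Recovering regularity}

From now on $a\in A_{b,L}$ is fixed. An orbit that is known to lie in $\A$ only from time $0$ on may have returns that are too deep for the exclusion to apply. We truncate these returns.

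\subsection{The truncated profile}
Let $z_0\in\A$. Put $m_0=0$, and call $0$ a \emph{restart}. For $t>0$, let $s$ be the last restart before $t$. Let $m_t$ be the largest dyadic number such that
\begin{equation}\label{res}
m_t\le d_t\qquad\text{and}\qquad e_t\delta_t\ge R(s,t)\delta_s .
\end{equation}
Call $t$ a restart if $m_t<d_t$. In that case $e_t\delta_t<4R(s,t)\delta_s$.

For $s\le k<t$, applying \eqref{res} at $k$ gives $R(s,t)\delta_s\le R(k,t)\delta_k$. With $k=t-1$ this shows that $m_t$ is well defined. Together with \eqref{basic} it shows that
\begin{equation}\label{norestart}
\text{$t$ is not a restart if $P(k,t)e_t\ge1$ for some $k\in[s,t)$.}
\end{equation}

\begin{prop}\label{regular}
The truncated profile of every point of $\A$ is regular.
\end{prop}

\begin{proof}
Suppose not. Among the sites $t$ that are not good, take those with the smallest $n=t^*$, and among these take the largest. Then the profile is regular on $[0,t]$. By \eqref{nest} it is also regular on $[t+1,n]$. The interval $(t,n)$ is forward good, so by \eqref{norestart} it contains no restart.

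Put $\ell=n-t$. Lower $m_t$ to $m=S(t,n)+1-\mu\ell$, and lower $m_n$ to $S(t,n)+1-2\mu\ell$. Both numbers are positive, because $S(t,n)\ge2\mu(\ell-1)$. In particular $t>0$. After a shift of time, (B2) holds. Put $\rho=\Lambda^{1-2m}$.

Let $s_0$ be the last restart before $t$. If some site of $[s_0,t)$ has $m_k>m$, let $s_1$ be the last one and lower $m_{s_1}$ to $m$. Then $R(s_1,t)\le\rho$, by Lemma \ref{comb}(c) and \eqref{basic}. If there is no such site, put $s_1=s_0$. Then $R(s_1,t)\delta_{s_1}\le\rho$ by \eqref{res}.

In either case there is a largest $s\in[s_1,t)$ with $R(s,t)\delta_s\le\rho$. After the shift, the profile on $[s,n]$ is bad, and the orbit realizes it. This contradicts $a\in A_{b,L}$.
\end{proof}

\subsection{Between restarts}
A \emph{run} is an interval $(s,n)$ such that $s$ is a restart, no site of $(s,n)$ is a restart, and $n$ is a record from $s+1$. Write $\ell=n-s$.

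\begin{lemma}\label{run}
A run is backward good and closed, and $R(s,n)\le e_n$. In particular
$$|\Delta(s,n)|\ge8^{-\ell}\Lambda^{S(s,n)}\ge8^{-\ell}\Lambda^{\mu(\ell-1)}.$$
If $s<n$ are consecutive restarts, then $(s,n)$ is a run, $m_n>m_s$, $S[s,n)\ge0$, and
$$\delta_s\delta_n\le(4B)^{s+\ell/2},\qquad s\le2\ell .$$
\end{lemma}

\begin{proof}
We show by induction that $R(s,t)\le e_t$ for $s<t\le n$. If $m_t\ge m_s$, this follows from \eqref{res}. Otherwise let $k$ be the last site of $[s,t)$ with $m_k\ge m_t$. Then $R(s,t)\le R(k,t)\le e_t$, by induction and Lemma \ref{comb}(c). The remaining assertions about runs follow from Lemmas \ref{comb}(b) and \ref{struct}.

Let $s<n$ be consecutive restarts. If $m_k\ge m_n$ for some $k\in[s,n)$, the last such $k$ contradicts \eqref{norestart}. So $n$ is a record from $s$, and $P(s,n)e_s\ge1$. Hence
$$e_n\delta_n\le4B^\ell e_s\delta_s,\qquad\delta_s\ge\Lambda^{-\ell}.$$
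By induction, $\delta_t^2\le(4B)^t\le\Lambda^{-t}$ at every restart $t$. The last two inequalities of the lemma follow.
\end{proof}

\section{Strange attractors}

The determinant $\Delta(s,n)$ is an entry of $DF^{n-s-1}(z_{s+1})$ in the coordinates $(x_{k-1},x_k)$. These differ from $(x_k,y_k)$ by a fixed affine map.

\subsection{Invariant measures}
Every invariant probability measure is carried by $\A$. By Lemma \ref{run}, each point of $\A$ has runs with $\ell\to\infty$ and $s\le2\ell$. Indeed, either there are infinitely many restarts, or infinitely many records follow the last one.

Let an ergodic measure have top exponent $\chi$, and let $\tau>0$. By Oseledets' theorem, almost every $z$ satisfies
$$\|DF^\ell(F^sz)\|\le C(z,\tau)\,e^{\tau s+(\chi+\tau)\ell}\qquad\text{for all }s,\ell\ge0 .$$
Hence $\chi\ge\mu\log\Lambda-\log8$. This proves (c) of the Main Theorem with $\lambda=\mu/2$.

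\subsection{Lebesgue typical orbits}
Let $G$ be the set of $z_0\in\A$ whose depths $(d_k)_{k\ge1}$ are finite and form a regular profile for which every interval $(0,n)$ is forward good.

\begin{prop}\label{typical}
Lebesgue almost every $z\in\A$ has an iterate in $G$ and satisfies $\chi(z)\ge\log\Lambda-K\log\log\Lambda$.
\end{prop}

\begin{proof}
Fix $s<n$ and a profile on $(s,n]$. Consider the points for which $(s,n)$ is a run with this profile. We describe them by $(x_s,x_{s+1})$, with $x_s\in[0,1)$. Area at time $0$ is $b^{-s-1}$ times area in these coordinates.

Divide the points into classes according to $\lfloor x_s/\ep\rfloor$, $\lfloor x_{s+1}\rfloor$ and the future label on $(s,n)$. There are at most $K^\ell\Lambda^{1+Q}$ classes, where $Q=Q(s,n)$.

Take two points of one class with the same $x_s$. Lemma \ref{future} applies with $u_s=\sigma=0$. Then $n$ is pinned at level $m_n$, because $(s,n)$ has load zero. By \eqref{dir},
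\begin{equation}\label{section}
|u_{s+1}|=|u_n|/|\bar\Delta(s,n)|\le C8^\ell\delta_n\Lambda^{-S(s,n)}.
\end{equation}
Lemma \ref{comb}(b) also gives
\begin{equation}\label{gain}
S(s,n)-Q\ge\mu\bigl(\ell-1-S(s,n)\bigr)\ge0 .
\end{equation}
Since $e_n\ge R(s,n)\ge(B/\Lambda)^\ell$, the number of possible values of $m_n$ is at most $\ell$ times a constant depending on $b$ and $L$. By \eqref{count}, the rest of the profile takes at most $(C\log\Lambda)^\ell$ values.

\emph{There are finitely many restarts.} Suppose that $n$ is the next restart after $s$. Fix $m_s$ as well; by Lemma \ref{run} this does not affect the count of profiles. We claim that any two points of one class satisfy $|u_s|\le C\delta_s$.

Let $j$ be the first site of $(s,n]$ with $m_j\ge m_s$. By Lemma \ref{comb}(c), $(s,j)$ is forward and backward good, and $P(s,j)e_s\ge\Lambda^{\mu(j-s)}$. So Lemma \ref{future} applies to $(s,j)$, and \eqref{basic} shows that $j$ is pinned at level $m_s$. Therefore
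$$\xi^+(s,j)\le C8^{j-s}\delta_s/P(s,j)\le e_s\delta_s .$$
Thus $s$ is pinned at level $m_s$, which proves the claim.

By the claim, \eqref{section}, \eqref{gain} and Lemma \ref{run}, the points with the given profile have area at most
$$b^{-s-1}K^\ell\Lambda\,\delta_s\delta_n\le b^{-1}\Lambda\,K^\ell b^{\ell/2}$$
at time $0$. This is summable over all profiles, all $\ell$ and all $s\le2\ell$. By the Borel--Cantelli lemma, almost every point has a last restart.

\emph{Growth after the last restart.} By \eqref{section} and \eqref{gain}, the points with a given run and a given profile have area at most
$$b^{-s-1}K^\ell\Lambda^{1-\mu(\ell-S(s,n])}.$$
Put $\tau=K\log\log\Lambda/\log\Lambda$ with $K$ large. For fixed $s$, the sum of these areas over all $n$ and all profiles with $S(s,n]\le(1-\tau)\ell$ is finite. Hence, for almost every point with last restart $s$,
$$S(s,n]>(1-\tau)(n-s)\qquad\text{for all large records $n$ from $s+1$.}$$
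Lemma \ref{run} now gives the bound on $\chi(z)$.

Finally, suppose that $t^*<\infty$ for all $t>s$. Put $t_0=s+1$ and $t_{i+1}=t_i^*$. These sites are records from $s+1$, and $S(t_0,t_i]\le2\mu(t_i-t_0)$. This contradicts the last display. So $t^*=\infty$ for some $t>s$, and then $z_t\in G$.
\end{proof}

\subsection{Long stable curves}
We use the coordinates $(x_0,x_1)$, with $x_0\in[0,1)$ for points of $G$.

\begin{lemma}\label{leaves}
Each $z=(x_0,x_1)\in G$ lies on the graph of a function $\phi_z\colon[-1,2]\to\mathbb R$ with Lipschitz constant at most $b/2$. All points of this graph are forward asymptotic to $z$. For $z,z'\in G$ and $x,x'\in[-1,2]$,
$$|\phi_z(x)-\phi_{z'}(x)|\le2|\phi_z(x')-\phi_{z'}(x')| .$$
\end{lemma}

\begin{proof}
Let $n$ be a record from $1$, so that $(0,n)$ is closed and forward good. Follow the curve $\{x_n=\text{const}\}$ through $z$. Let $u_k$ be the displacement of the orbit along it. Put $\tilde V_k=g'(x_k+u_k)$ on $(0,n)$, and $\tilde V_k=V_k$ elsewhere.

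As long as $|u_k|\le b^k$ for $0<k<n$, the sum in the definition of matching at $t$ is at most
$$(t+1)\Lambda b^t\le(t+1)\eta^te_t\le e_t/100 .$$
So $(0,n)$ is forward tame for $\tilde V$. The implicit function theorem then continues the curve as a graph, with $du_k/du_0=b^k\tilde\alpha_k(0,n)$ and hence $|du_k/du_0|\le b^k/2$. The curve thus extends over $|u_0|\le2$, as the graph of a function $\phi_{z,n}$, and $|u_k|\le b^k$ on it.

Compare $\phi_{z,n}$ and $\phi_{z',n'}$ at the same $x$. If their values differ by $v$, the two orbits differ by at most $\Lambda^{k-1}|v|$ at time $k\ge1$. By Lemma \ref{lip}, their slopes differ by at most $2\eta|v|+b^n+b^{n'}$. Gronwall's inequality shows that $\phi_{z,n}$ converges as $n\to\infty$, and that the limits have the stated properties.
\end{proof}

\subsection{Conclusion}
The map $F$ is the composition of the time-one maps of the vector fields $(\log b)y\,\partial_y$, $L\Phi(x)\partial_y$ and $(a+y)\partial_x$. Cutting these off for large $|y|$, we obtain a $C^\infty$ diffeomorphism of a torus that agrees with $F$ on $\A$.

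Fix $p\ge1$. By Proposition \ref{typical} and Burguet's theorem, the basins of countably many ergodic SRB measures of $F^p$ cover almost all of $\A$. The set $G$ has positive area. So one of these measures, say $\nu$, has a basin that meets $G$ in a set $G'$ of positive area. By Lemma \ref{leaves} and Fubini's theorem, the set
$$T=\{\phi_z(0):z\in G'\}$$
has positive outer measure.

Let $\nu'$ be any ergodic SRB measure of $F^p$. We show that $\nu'=\nu$. Choose a compact arc $\Gamma\subset\A$ in an unstable manifold such that almost every point of $\Gamma$ is generic and Lyapunov regular for $\nu'$ \cite{Le}. By (c), the length of $F^k\Gamma$ grows at exponential rate at least $\lambda\log L$.

We claim that the lift of some $F^k\Gamma$ has an $x$-projection of length at least $3$. Otherwise all these lifts have diameter less than $5$ in the coordinates $(x_{k-1},x_k)$. In these coordinates the derivatives of $F$ of orders $1,\dots,r$ are $O_r(L)$. For a curve whose images have diameter bounded by a fixed constant, Yomdin's reparametrization theorem \cite[Theorem 2.1]{Yo} bounds the growth rate of the length by
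$$\tfrac2r\log L+O_r(\log\log L).$$
For a fixed $r>2/\lambda$ this is a contradiction, and the claim follows. By \eqref{rec}, all later images also have projections of length at least $3$. So we may take $k$ divisible by $p$.

Let $z\in G'$. An integer translate of the lift of $F^k\Gamma$ contains an arc along which $x'_0$ runs from $x_0-1$ to $x_0+1$ inside this interval. By \eqref{rec}, $x'_1-x_1=\pm1+O(\eta)$ at its two ends. Hence this arc crosses the graph of $\phi_z$.

Only finitely many translates are involved. By Lemma \ref{leaves}, the map that sends a crossing point on the graph of $\phi_z$ to $\phi_z(0)$ is Lipschitz, and its image is $T$. So a subset of $F^k\Gamma$ of positive outer length lies in the basin of $\nu$. Almost every point of $F^k\Gamma$ lies in the basin of $\nu'$. Therefore $\nu'=\nu$.

Ergodic components of SRB measures are SRB measures \cite{Le}. So each $F^p$ has exactly one SRB measure, and it is ergodic. The SRB measure of $F$ is also an SRB measure of $F^p$. It is thus ergodic for every power of $F$, and hence Bernoulli \cite{Le}. Its basin contains almost every point of $\A$, and therefore almost every point of the cylinder. This proves (a).

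By Burguet's theorem, the positive exponent of $\nu$ equals $\chi(z)$ for almost every $z\in\A$. Proposition \ref{typical} and the bound $\|DF\|\le C\Lambda$ give (b). Together with Proposition \ref{measure}, this proves the Main Theorem. \qed

\end{document}
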